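\documentclass[12pt]{article}
\title{Wilson's algorithm for Brownian beads}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts,amsmath,amsthm}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ev}{{\mathbf E}}
\newcommand{\pr}{{\mathbf P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\QD}{\mathrm{QD}}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
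\newcommand{\sH}{\mathsf H}
\newcommand{\sP}{\mathsf P}
\newcommand{\sW}{\mathsf W}
\newcommand{\sZ}{\mathsf Z}

\begin{document}
\maketitle

\begin{abstract}\noindent
Run planar Brownian motions from a dense sequence of points, each until it
hits the boundary or an earlier path, and fill in their holes. With
probability $2/3$, discard the first bead of a path, along with everything
that later attaches to it. We prove that the law of the remaining forest does
not depend on the sequence. Its contour is a boundary-filling $\SLE_6$, whose
bubbles on one side are exactly the remaining beads. With Brownian loops added
or removed, the same algorithm gives $\SLE_\kappa$ for every $\kappa\in(4,8)$.
The first bead is then kept with probability $1-4/\kappa$.
\end{abstract}

\section{Introduction}

Planar Brownian motion and $\SLE_6$, the scaling limit of critical percolation
interfaces, look the same from the outside. This was the key to the Brownian
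intersection exponents \citep{lsw01}, and it is explained by conformal
restriction \citep{lsw03}. On the inside they differ: one has dimension $2$ and
crosses itself, the other has dimension $7/4$ and does not. Here we show that
the inside of $\SLE_6$ is nevertheless made of Brownian hulls. The whole curve
can be built from independent Brownian motions and a biased coin.

Let $D$ be the unit disk. All definitions are carried to other simply connected
domains by conformal maps. A {\bf hull} is the closure $K$ of a connected subset
of $D$, such that $D\setminus K$ is connected and $K$ meets $\partial D$ in a
single point, the {\bf root}. The {\bf Brownian hull} from $z$ is the trace of a
Brownian motion run from $z$ until it hits $\partial D$, with its holes filled
in. The components of its interior are its {\bf beads}. They are the filled
versions of the beads of \cite{virag}, and they form a chain leading from $z$ to
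the root. The point $z$ lies in the {\bf first bead}.

Fix distinct $a,b\in\partial D$, and let $I$ be the arc on the left as one goes
from $a$ to $b$. Paint $I$ black and the other arc white. Take a dense sequence
$z_1,z_2,\dots$ in $D$. At step $n$ of the {\bf algorithm}, do nothing if $z_n$
is covered by an earlier hull. Otherwise:
\begin{enumerate}
\item Run a Brownian motion from $z_n$ until it hits $\partial D$ or an earlier
hull of either color, and take its hull.
\item Paint this hull with the color of its root.
\item With probability $2/3$, repaint the closure of its first bead white.
\end{enumerate}
Each bead has a {\bf branch}, the closed chain of beads which joins it to
$\partial D$. To find it, follow the hull of the bead to its root, continue along
the hull on which that root lies, and so on.

Now let $\eta$ be an $\SLE_6(-1;1)$ from $a$ to $b$, with force points on the two
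sides of $a$. This version of $\SLE_6$ visits every point of $I$, and it is an
initial segment of the boundary-filling loop of \cite{msw}. Away from
$\partial D$ it is locally absolutely continuous with respect to ordinary
$\SLE_6$. The components of $D\setminus\eta$ on the left side of $\eta$ are its
{\bf left bubbles}. The curve closes each of them at some time $\tau$, by
returning to the point it visited at an earlier time $\sigma$. One left bubble is
an {\bf ancestor} of another if its interval $[\sigma,\tau]$ contains that of the
other. The {\bf branch} of a left bubble is the closure of the union of the
bubble and its ancestors.

\begin{theorem}\label{main}
For every dense sequence $(z_n)$, the algorithm can be coupled with $\eta$ so
that the black beads are exactly the left bubbles of $\eta$, with the same
branches. The curve $\eta$ is the contour of the black forest, and its range is
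the intersection of the closures of the black beads and of the white beads. In
particular, the law of the black forest does not depend on $(z_n)$.
\end{theorem}

The model for Theorem \ref{main} is the algorithm of \cite{wilson}. There,
loop-erased random walks started in any order produce the uniform spanning tree,
whose contour converges to $\SLE_8$ \citep{lsw04}. In our algorithm no loops are
erased. This makes the union of the paths depend on the order, and the coin
removes the dependence. No other bias does so (Remark \ref{bias}).

The main step is to find the law of one branch. Let $\omega(z,I)$ denote harmonic
measure.

\begin{theorem}\label{branch}
A point $z$ lies in a left bubble of $\eta$ with probability
$\frac13\omega(z,I)$. Given this event, the branch $K$ of that bubble is a
Brownian hull from $z$ conditioned to be rooted in $I$. Given $K$, the curve
$\eta$ is an $\SLE_6(-1;1)$ from $a$ to $b$ in $D\setminus K$.
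\end{theorem}

For several points $z_1,\dots,z_n$, run the algorithm without colors. Let
$\Gamma_i$ be the branch of the bead containing $z_i$, and let $N$ be the number
of Brownian motions used.

\begin{theorem}\label{exchange}
On the event that $z_1,\dots,z_n$ all lie in left bubbles of $\eta$, their
branches have the distribution
$$
\ev\big[\,3^{-N};\ (\Gamma_1,\dots,\Gamma_n)\in\cdot\,,\
\mbox{\rm all }\Gamma_i\mbox{\rm\ are rooted in }I\,\big].
$$
Consequently the law of $(\Gamma_1,\dots,\Gamma_n)$, weighted by $3^{-N}$, does
not depend on the order in which the points are treated.
\end{theorem}

The last assertion is about Brownian motion alone. It plays the role for hulls
that the identity of \cite{fomin} plays for loop-erased walks.

All this extends to the whole range in which SLE has bubbles.

\begin{theorem}\label{general}
Let $\kappa\in(4,8)$ and $c=(6-\kappa)(3\kappa-8)/(2\kappa)$. There is a
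conformally invariant law $\sH_z$ on hulls containing $z$ such that Theorems
\ref{main}--\ref{exchange} hold with the Brownian hull replaced by $\sH_z$, the
curve replaced by $\SLE_\kappa(\kappa/2-4;\kappa/2-2)$, and the probability $1/3$
of keeping a first bead replaced by
$$p=1-4/\kappa.$$
For $\kappa=6$, $\sH_z$ is the law of the Brownian hull. For $\kappa<6$, it is
the law of the filled union of the Brownian path and the clusters it meets in an
independent loop soup of intensity $c/2$. For $\kappa>6$, the filled union of a
sample of $\sH_z$ and the loops it meets in an independent soup of intensity
$-c/2$ is a Brownian hull.
\end{theorem}

The loop measure is normalized as in \cite{loopsoup}. Loop soup clusters are
known to give simple SLE curves \citep{sw,ww}, and for $\kappa\in(4,6)$ Theorem
\ref{general} builds non-simple ones from them. For $\kappa>6$ the hull is a
partial loop erasure of the Brownian hull, in the spirit of the loop-catcher of
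\cite{cai}.

\cite{virag} showed that the beads of a Brownian excursion form a Poisson process
after conformal maps, and \cite{dubedat} decomposed SLE in a similar way. We use
another Poisson structure of the beads, which appears on Liouville quantum
gravity. There the bubbles of $\SLE_\kappa$ form stable looptrees \citep{dms}.
The same work shows that, at $\kappa=6$, the chain of disks along a branch of
such a tree has the same weight as the chain between the two sides of a Brownian
excursion. That coincidence is our starting point. We use it through the welding
theorems of \cite{ahs23,ahs24} and \cite{ahsy}, and the restriction theory of
\cite{wu}, \cite{qian} and \cite{caigao}. Welding has been applied to Brownian
hulls before, by \cite{cfsx}. The number $1-4/\kappa$ also arises as a limiting
case of formulas of \cite{lsyz} for boundary loop ensembles. To our knowledge the
description of the branch, the exchange identity and the algorithm are new.

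Section \ref{s.disks} collects the results we quote. In Section
\ref{s.excursion} we stop an excursion at one of its beads and obtain a
restriction measure on hulls. Section \ref{s.branches} shows that this measure
also governs the branches of SLE. The coin enters in Section \ref{s.order}, where
we prove Theorems \ref{main} and \ref{exchange}. Until then $p$ is an unknown
constant. It is computed in Section \ref{s.value}, which ends with some open
problems.

\section{Quantum disks and forests}\label{s.disks}

From now on $\kappa\in(4,8)$ is fixed, $\gamma=4/\sqrt\kappa$ and
$\alpha=\kappa/4\in(1,2)$. The curve $\eta$ is an
$\SLE_\kappa(\kappa/2-4;\kappa/2-2)$, and we write $\SLE$ for its law. The sign
$\propto$ means equality up to a factor in $(0,\infty)$ that depends only on
$\kappa$.

A {\bf quantum surface} is a domain with $\gamma$-Liouville area and boundary
length measures, taken modulo conformal maps. We write $|\cdot|$ for total
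boundary length. Let $\MM(W)$ be the infinite measure on two-pointed quantum
disks of weight $W$, as in \cite{ahs23}. Let $\QD$ be the measure on unmarked
quantum disks. The measures $\QD_1$ and $\QD_2$ are obtained from it by marking
one or two points according to the unnormalized length measure.

\begin{fact}[\citealp{dms,ag,ahs23}]\label{disks}
We have $\MM(2)=\QD_2$. Under $\QD_1$ the boundary length has density
proportional to $\ell^{-1-\alpha}$. Given the length $\ell$, the mean area is
$A_0\ell^2$ with $0<A_0<\infty$.
\end{fact}

Let $\mu$ be a conformally invariant measure on curves or sets. We write
$\QD\otimes\mu$ for the measure on decorated surfaces obtained by embedding the
disk in $D$ and sampling from $\mu$ independently. The factor $\QD$ can be
{\bf cancelled}: if $\QD\otimes\mu=\QD\otimes\mu'$, then $\mu=\mu'$. Indeed, mark
three points by length and map them to three fixed points of $\partial D$. Both
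sides then become product measures. The same holds for $\QD_2$ and measures
invariant under the maps fixing $a$ and $b$.

\subsection*{Chains and excursions}

Let $\Pi(dx)=x^{-1-\alpha}dx/\Gamma(-\alpha)$ on $(0,\infty)$. Let $\sB$ be the
multiple of $\QD_1$ under which the length has distribution $\Pi$. Let $\sB_2$ be
$\sB$ with a second point marked by length.

Choose $h$ from Lebesgue measure on $(0,\infty)$, take a Poisson process on
$[0,h]$ with intensity $ds\times\sB_2$, and join its disks in order at their
marked points. The result is a {\bf chain}, and we call its distribution $\sC$.
By the definition of thin disks, $\sC\propto\MM(\gamma^2-2)$.

A {\bf spine} $S$ is a chain with a {\bf terminal disk} $\beta$ attached at its
far end. The other end is the root of $S$, and $|S|$ is the sum of the lengths of
all its disks. Set $\sS=\sC\times\sB$. By the Mecke formula, a chain with one disk
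marked by counting measure has distribution
\begin{equation}\label{mecke}
\sC\times\sB_2\times\sC\ =\ \sS(dS)\ \one(0<v<|\beta|)\,dv\ \sC(dC').
\end{equation}
Here $v$ is the position on $\beta$ at which the remaining chain $C'$ begins.

For distinct $x,y\in\partial D$, let $\sP_{x,y}$ be the law of the closed region
between two simple curves from $x$ to $y$. The right curve is an
$\SLE_{\gamma^2}(\gamma^2-2;0)$. Given it, the left curve is an
$\SLE_{\gamma^2}(0;\gamma^2-4)$ in the domain to its left. The {\bf excursion
measure}
$$
\sE_D=\iint \sP_{x,y}\,\frac{|dx|\,|dy|}{|x-y|^2}
$$
is conformally invariant. For $\kappa=6$ it describes filled Brownian excursions.

Call a compact $A\subset\overline D$ an {\bf obstacle} if $D\setminus A$ is
simply connected. Let $\Lambda_D(K,A)$ be the mass of Brownian loops in $D$ that
meet both $K$ and $A$. The law $\sP_{x,y}$ satisfies chordal restriction with
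central charge $c$ and exponent $1$ \citep[Proposition 6.2]{qian}. This means
that, on excursions with both endpoints in $\partial D\setminus A$,
\begin{equation}\label{Erestr}
\sE_{D\setminus A}(dK)=\one(K\cap A=\emptyset)\,e^{c\Lambda_D(K,A)/2}\,\sE_D(dK).
\end{equation}
The formula also holds for each fixed pair of endpoints.

\begin{lemma}\label{three}
Up to a constant factor, $\QD\otimes\sE$ is obtained as follows. Sample
$(D_L,C,D_R)$ from $\QD_1\times\sC\times\QD_1$, restricted to the event that
$|D_L|$ and $|D_R|$ exceed the lengths of the left and right sides of $C$. Place
the marked points of both disks at the far end of $C$. Weld the two sides of $C$
by length to the adjacent arcs of $D_L$ and $D_R$. The chain becomes the
excursion.
\end{lemma}

\begin{proof}
By \citet[Theorems 2.2 and 2.3]{ahs23}, the welding of disks of weights $2$,
$\gamma^2-2$ and $2$, integrated over the two interface lengths, is proportional
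to $\MM(\gamma^2+2)\otimes\sP_{x,y}$. Under $\MM(2)=\QD_2$ the distance from one
marked point to the other is chosen from Lebesgue measure. So this welding is the
one in the statement, and it remains to show that
\begin{equation}\label{noins}
\MM(\gamma^2+2)\propto\QD\otimes\frac{|dx|\,|dy|}{|x-y|^2}.
\end{equation}

We use two results of \cite{ahs24}. By their Theorem 1.2, embedding $\QD$ in the
half-plane $\HH$ according to Haar measure on its automorphisms gives a multiple
of the Liouville field. By their Theorem 2.13, for $W>\gamma^2/2$, embedding
$\MM(W)$ in $(\HH,0,\infty)$ according to Haar measure on dilations gives a
multiple of the Liouville field with insertions of size $\gamma+(2-W)/\gamma$ at
$0$ and $\infty$. For $W=\gamma^2+2$ the insertions vanish.

Haar measure on automorphisms is the product of the measure $dx\,dy/(x-y)^2$ for
the preimages of $0,\infty$ and Haar measure on dilations. Hence the two sides of
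(\ref{noins}) are proportional after a Haar-distributed dilation. Restrict to the
event that the half-disk about $0$ containing half of the area has radius in
$[1,e]$. This event has the same Haar measure for every surface, and
(\ref{noins}) follows.
\end{proof}

\subsection*{Forests}

Let $X$ be the stable process with no negative jumps and
$\ev e^{-\lambda X_t}=e^{t\lambda^\alpha}$. Its L\'evy measure is $\Pi$. Run it
until the time $T$ at which it hits $-\ell$. This path codes a family of
looptrees \citep{ck} planted on a segment of length $\ell$, the {\bf base}. Each
jump gives a loop of the same length, and at time $t$ the contour is in the tree
planted at $-\inf_{[0,t]}X$. Fill each loop with an independent quantum disk of
that length. The result is a {\bf forest} of {\bf duration} $T$. We call its law
$\sF_\ell$.

Let $\zeta$ be the right boundary of $\eta$. By SLE duality and reversibility,
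$\zeta$ is an $\SLE_{\gamma^2}(-\gamma^2/2;\gamma^2/2-2)$. Call the components of
$D\setminus\zeta$ on its left {\bf pockets}. Given $\zeta$, the curve $\eta$ is an
$\SLE_\kappa(\kappa/2-4;\kappa/2-4)$ in each pocket \citep[Theorem 1.4 and
Proposition 7.30]{ig1}; see also \cite{ig2}.

By \citet[Theorem 2.2]{ahs23}, $\zeta$ cuts $\MM(2)$ into disks of weights
$2-\gamma^2/2$ and $\gamma^2/2$. By \citet[Proposition 3.25]{ahsy}, $\eta$ cuts
the first of these into two forests, which determine it. Their distribution is
proportional to $\int\sF^t\times\sF^t\,dt$, where $\int\sF^t\,dt$ is the
disintegration of $\int\sF_\ell\,d\ell$ by duration. We need the following
summary.

\begin{fact}\label{forest}
Under $\QD_2\otimes\SLE$, the left bubbles form a forest $\FF$ with base $I$. Let
$\RR$ consist of the right forest and the disk to the right of $\zeta$. For some
kernel $\rho$, the pair $(\FF,\RR)$ has distribution
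$$
\int_0^\infty d\ell\ \sF_\ell(d\FF)\,\rho_{T(\FF)}(d\RR).
$$
It determines the decorated surface, which we call its {\bf welding}.
Topologically, $\overline D$ is the quotient of $\FF$ and $\RR$ in which points of
the two forests with equal contour times are identified. The common contour is
$\eta$.
\end{fact}

A disk $\beta$ of a forest forms a spine $S$ together with its ancestors. Let $u$
be the position of the root of $S$ on the base. Let $\FF'$ be the forest coded by
$X$ with the jumps belonging to $S$ deleted. Its base is the old base with the
contour of $S$ inserted at $u$, and its duration is unchanged. The next lemma is
the spinal decomposition of stable trees; see \citet[Proposition 3.1.3]{dl02} and
\citet[Lemma 3.4]{dl05}.

\begin{lemma}\label{spine}
For every measurable $G\ge0$,
$$
\int\sF_\ell(d\FF)\sum_{\beta}G(u,S,\FF')
=\int_0^\ell du\int\sS(dS)\int\sF_{\ell+|S|}(d\FF')\,G(u,S,\FF').
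$$
\end{lemma}

\begin{proof}
By the Mecke formula, summing over jumps amounts to inserting a jump of size $x$
at time $t$, with $(t,x)$ chosen from $dt\times\Pi$. Reverse $X$ from time $t$.
The ancestors of the new loop are the jumps by which the reversed process passes
its supremum. The level of the supremum splits each of them into a left and a
right length.

Excursion theory for the reversed process, as in the references above, gives the
following under $dt\times\pr$. The ancestors form a chain with distribution
$\sC$, and $u=-\inf_{[0,t]}X$ independently has Lebesgue distribution. Given
these, the remaining pieces of $X$ on $[0,t]$ are independent copies of $X$, run
until they have descended by $u$ and by the left lengths, respectively.

The condition $t<T$ reads $u<\ell$. After the inserted jump, the path is a fresh
copy of $X$, run until it has descended by the sum of $x$, the right lengths and
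$\ell-u$. The concatenation of all these pieces is a copy of $X$ run until it
hits $-\ell-|S|$.
\end{proof}

\subsection*{Uniqueness of welding}

The $\SLE_{\gamma^2}$-type curves above are locally boundaries of H\"older
domains \citep{rs}. They are therefore removable for continuous $W^{1,2}$
functions \citep{js}. This property is local, so such curves can be removed one
at a time. Thus a homeomorphism which is conformal off finitely many of them is
conformal.

For non-simple curves we use a theorem of \cite{mmq}, which involves two
conditions on a curve. Condition H1 says that for each compact subset of the
domain and each $\theta\in(0,1)$, the number of crossings of annuli with center in
that set and radii $\varepsilon$, $\varepsilon^\theta$ stays bounded as
$\varepsilon\to0$. Condition H2 of their paper is a quantitative statement that
the curve does not trace itself. Both concern only small balls in compact subsets
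of the domain, and both are preserved by conformal maps.

\begin{fact}[{\citealp[Theorem 1.2 and Section 4]{mmq}}]\label{mmq}
Let $\varphi$ be a homeomorphism between simply connected domains, conformal off
a non-self-crossing chordal curve $\xi$. Suppose that $\xi$ has zero area and
satisfies H1, and that $\varphi(\xi)$ satisfies H2 and locally has upper
Minkowski dimension at most some $d<2$. Then $\varphi$ is conformal. Ordinary
$\SLE_\kappa$ a.s.\ has all four properties.
\end{fact}

The curve $\SLE_\kappa(\kappa/2-4;\kappa/2-4)$ has these properties too. Indeed,
it is a conformal image of the part of an ordinary $\SLE_\kappa$ in one component
between its left and right boundaries \citep[Proposition 7.30]{ig1}.

\section{Initial pieces of an excursion}\label{s.excursion}

Let $S$ be a spine, and let $(\hat D,\hat x)$ be a one-pointed disk with
$|\hat D|>|S|$. Let $J$ be the boundary arc of length $|S|$ that starts at
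$\hat x$. Glue $J$ by length to the contour of $S$, starting and ending at the
root. Topologically the result is a closed disk. It contains a copy $K$ of $S$,
which meets the boundary only at its root. A {\bf zipping} of $(S,\hat D,\hat x)$
is a conformal structure on this disk that agrees with those of the pieces.

Mark a bead $\beta$ of an excursion by counting measure. Let $K$ be the part of
the excursion up to and including $\beta$, and let $K'$ be the rest. We write
$\sE^\bullet_D$ for the resulting measure on pairs $(K,K')$.

\begin{proposition}\label{zip}
For $\sS\times\QD_1$-almost every $(S,\hat D,\hat x)$ with $|\hat D|>|S|$, the
zipping exists and is unique. The zipped surface, decorated by $K$, has
distribution
$$\sZ=\QD\otimes m$$
for a conformally invariant measure $m=m_D$ on hulls. Moreover,
\begin{equation}\label{markov}
\sE^\bullet_D(dK,dK')=m_D(dK)\,\sE_{D\setminus K}(dK')\,
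\one(K'\mbox{\rm\ goes from }\partial\beta\mbox{\rm\ to }\partial D).
\end{equation}
\end{proposition}

\begin{proof}
Mark a disk of the chain in Lemma \ref{three}. By (\ref{mecke}), the chain splits
into a spine $S$, a position $v$ and a chain $C'$. The far end of the original
chain is the far end of $C'$.

First weld $D_L$ and $D_R$ to $C'$ only. By Lemma \ref{three} again, this gives a
surface $\hat D$ with an excursion $K'$, distributed as $\QD\otimes\sE$. The
constant factor is the same as before. Let $e$ and $y$ be the first and last
points of $K'$. The remaining constraint is that the two arcs from $e$ to $y$ are
longer than the two sides of $S$, measured from the position $v$ to the root. The
remaining welding glues $S$ to an arc $J$ around $e$, and so it is a zipping.

Fix $(S,\hat D,K')$. The initial point $\hat x$ of $J$ moves at unit speed with
$v$, so we may replace $dv$ by the length measure for $\hat x$. Let
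$J_\beta\subset J$ be the arc that is glued to $\beta$. The constraints become
$$
|\hat D|>|S|,\qquad e\in J_\beta,\qquad y\notin J.
$$
So $\QD\otimes\sE^\bullet$ can be sampled in two stages. First choose
$(S,\hat D,\hat x)$ from $\sS\times\QD_1$, with $|\hat D|>|S|$. Then choose $K'$
from $\sE_{\hat D}$, restricted to excursions from $J_\beta$ to the complement of
$J$. These two arcs are nontrivial and have disjoint closures. Hence the mass $g$
of the second stage lies in $(0,\infty)$.

It follows that almost every triple has a zipping in which $\partial K$ lies on
the two $\SLE_{\gamma^2}$-type curves bounding an excursion. These curves are
removable, so the zipping is unique. In particular it does not depend on $K'$.
The number $g$ is a conformal invariant of the pair $(D,K)$. Integrating out $K'$
shows that $\sZ=\QD\otimes m$, where $m$ is $1/g$ times the first marginal of
$\sE^\bullet$. Keeping $K'$ and cancelling $\QD$ gives (\ref{markov}).
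\end{proof}

Under $m$, the hull $K$ is a chain of Jordan domains, which are the components of
its interior. We keep the name $\beta$ for the one farthest from the root.

\begin{lemma}[Restriction]\label{restr}
Let $A$ be an obstacle. On hulls rooted in $\partial D\setminus A$,
$$
m_{D\setminus A}(dK)=\one(K\cap A=\emptyset)\,e^{c\Lambda_D(K,A)/2}\,m_D(dK).
$$
The same holds for each fixed root.
\end{lemma}

\begin{proof}
Consider marked excursions with both endpoints in $\partial D\setminus A$. We have
$$
\Lambda_D(K\cup K',A)=\Lambda_D(K,A)+\Lambda_{D\setminus K}(K',A).
$$
Apply (\ref{Erestr}) in $D$, then (\ref{markov}) in $D$, and then (\ref{Erestr})
in $D\setminus K$. This gives
$$
\sE^\bullet_{D\setminus A}(dK,dK')
=\one(K\cap A=\emptyset)\,e^{c\Lambda_D(K,A)/2}\,m_D(dK)\,
\sE_{D\setminus(A\cup K)}(dK'),
$$
where $K'$ goes from $\partial\beta$ to $\partial D\setminus A$. By
(\ref{markov}) in $D\setminus A$, the left side also equals
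$m_{D\setminus A}(dK)\,\sE_{D\setminus(A\cup K)}(dK')$. For each $K$, the mass of
these $K'$ is positive and finite. Dividing by it proves the formula.

For the last claim, disintegrate (\ref{markov}) by the starting point of the
excursion. It holds for almost every starting point, and hence for every one by
rotation invariance. The argument can then be repeated with that point fixed.
\end{proof}

\section{The branches of SLE}\label{s.branches}

For a left bubble $\beta$ of $\eta$, let $K_\beta$ denote its branch. If $K$ is a
hull rooted in $I$, let $\ev_{D\setminus K}$ refer to the curve from $a$ to $b$ in
$D\setminus K$. Its left arc consists of $I$ and the boundary of $K$.

\begin{proposition}[Markov property for branches]\label{campbell}
For every measurable $G\ge0$,
$$
\ev\sum_\beta G(K_\beta,\eta)
=\int m(dK)\,\one(K\mbox{\rm\ is rooted in }I)\ \ev_{D\setminus K}\,G(K,\eta).
$$
\end{proposition}

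\begin{proof}
Take $\QD_2\otimes\SLE$, mark a left bubble $\beta$ by counting measure, and let
$K=K_\beta$. This set is the image of a spine $S$ of the forest $\FF$.

\medskip
{\bf Cutting the forest.} The forests $\FF$ and $\FF'$ have the same duration.
Apply Fact \ref{forest} and Lemma \ref{spine}, and substitute
$\hat\ell=\ell+|S|$. We find that $(S,u,\FF',\RR)$ has distribution
$$
\sS(dS)\,du\int d\hat\ell\ \one(0<u<\hat\ell-|S|)\,
\sF_{\hat\ell}(d\FF')\,\rho_{T(\FF')}(d\RR).
$$
So by Fact \ref{forest} the pair $(\FF',\RR)$ has a welding $(\hat D,\hat\eta)$,
and $(S,u,\hat D,\hat\eta)$ has distribution
\begin{equation}\label{cutlaw}
\one(0<u<\hat\ell-|S|)\ \sS(dS)\,du\ (\QD_2\otimes\SLE)(d\hat D,d\hat\eta).
\end{equation}
Here $\hat\ell$ is the length of the left arc of $\hat D$.

\medskip
{\bf The welding is the complement of the branch.} The closures of $D$ and
$\hat D$ are quotients of $(\FF,\RR)$ and $(\FF',\RR)$. Consider the equivalence
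classes that meet neither the spine nor the outer boundary. They are the same in
the two quotients, and they form an open set in each. So there is a homeomorphism
$\varphi:\hat D\to D\setminus K$ that matches the pieces. It is conformal off
$\hat\eta$, it extends continuously to the boundary, and
$\varphi\circ\hat\eta=\eta$. It also maps the right boundary $\hat\zeta$ of
$\hat\eta$ to $\zeta$.

Let $\hat V$ be a pocket of $\hat\eta$. Then $V=\varphi(\hat V)$ is contained in a
pocket of $\eta$. The part of $\eta$ in $V$ therefore has zero area and satisfies
H1. The part of $\hat\eta$ in $\hat V$ is an
$\SLE_\kappa(\kappa/2-4;\kappa/2-4)$, so it has the other two properties in Fact
\ref{mmq}. Hence $\varphi^{-1}$ is conformal on $V$. Thus $\varphi$ is conformal
off $\hat\zeta$. This simple curve is removable, so $\varphi$ is conformal.

\medskip
{\bf Zipping back.} It follows that $(D,K)$ is the zipping of
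$(S,\hat D,\hat x)$, where $\hat x$ is the point at distance $u$ from $a$ on the
left arc. In (\ref{cutlaw}), the points $a,\hat x,b$ are all chosen by length,
subject to $J$ lying in the left arc. Equivalently, we may sample
$(S,\hat D,\hat x)$ as in Proposition \ref{zip}, choose $a$ and $b$ by length on
the boundary of the zipped surface, and require the root to lie in $I$.

By Proposition \ref{zip}, $(D,a,b,K)$ then has distribution $\QD_2\otimes m$,
restricted to roots in $I$. By (\ref{cutlaw}), given all this, $\hat\eta$ has law
$\SLE$ in $\hat D$. So $\eta$ has law $\SLE$ in $D\setminus K$. Cancelling $\QD_2$
completes the proof.
\end{proof}

Define
$$p=m(z\in\beta).$$
By conformal invariance, $p$ does not depend on $z$, and under
$m(\,\cdot\,;z\in\beta)$ the root is distributed as $p$ times harmonic measure
from $z$. Proposition \ref{campbell} now shows that $z$ lies in a left bubble with
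probability $p\,\omega(z,I)$. Left bubbles exist and $I$ is arbitrary, so
$0<p\le1$. We may therefore define the probability measure
$$\sH_z=p^{-1}\,m(\,\cdot\,;\,z\in\beta).$$
Under $\sH_z$ the first bead is $\beta$. Proposition \ref{campbell}, restricted to
$z\in\beta$, is Theorem \ref{branch} with $\sH_z$ and $p$ in place of the Brownian
hull and $1/3$.

\begin{proposition}\label{identify}
The law $\sH_z$ is related to Brownian motion as stated in Theorem \ref{general}.
\end{proposition}

\begin{proof}
Let $A$ be an obstacle with $z\notin A$. Integrating Lemma \ref{restr} over the
event $z\in\beta$ gives
\begin{equation}\label{avoid}
\int\one(K\cap A=\emptyset)\,e^{c\Lambda_D(K,A)/2}\,\sH_z(dK)
=\omega_{D\setminus A}(z,\partial D\setminus A).
\end{equation}
The right side is the probability that the Brownian hull from $z$ avoids $A$. As
usual in restriction theory \citep{lsw03,wu}, the events $\{K\cap A=\emptyset\}$
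determine the law of a hull containing $z$. Indeed, they are stable under
intersection, and countably many of them separate such hulls.

If $\kappa=6$, then $c=0$ and we are done. If $\kappa>6$, then $c<0$, and
$e^{c\Lambda_D(K,A)/2}$ is the probability that no loop of a soup of intensity
$-c/2$ meets both $K$ and $A$. So the left side of (\ref{avoid}) is the
probability that the enlarged hull avoids $A$, and the claim follows.

Let $\kappa<6$, so that $0<c<1$. Take $z=0$ and condition the root to be $1$. For
an obstacle $A$ avoiding $0$ and $1$, let $f:D\setminus A\to D$ be the conformal
map fixing these points. Lemma \ref{restr} says that the conditioned law $\mu$
satisfies
$$
\one(K\cap A=\emptyset)\,\mu(dK)
=f'(1)\,e^{-c\Lambda_D(K,A)/2}\,(f^{-1}_*\mu)(dK).
$$
This is radial restriction with central charge $c$, exponent $0$ at the interior
point and exponent $1$ at the root. The filled union of a Brownian motion from $0$
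to $1$ and the clusters it meets has the same property \citep{qian}. For
$c\in(0,1]$ there is at most one radial restriction law with given exponents
\citep[Section 2]{caigao}. The two laws therefore agree, and in both models the
root is uniform.
\end{proof}

\section{Independence of the order}\label{s.order}

In this section the algorithm uses hulls of law $\sH_z$ in the uncovered domain,
and it keeps a first bead with probability $p$. Let $D_n$ be the domain left
uncovered after $n$ steps. For a finite list $\mathbf z$ of points, let
$\sW_{\mathbf z}$ be the law of their branches in the uncolored algorithm,
weighted by $p^N$.

\begin{proof}[Proof of Theorem \ref{exchange}]
We prove the formula by induction on $n$, together with the following statement.
Given that $z_1,\dots,z_n$ lie in left bubbles, and given their branches, $\eta$
has law $\SLE$ in the complement $D_n$ of these branches. For $n=0$ there is
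nothing to prove.

Suppose first that $z_{n+1}\notin D_n$. The curve a.s.\ misses $z_{n+1}$, so this
point lies in a bubble of one of the known branches. Its own branch is then
determined, and the algorithm skips it.

Otherwise, apply Theorem \ref{branch} in $D_n$. The left arc of $D_n$ consists of
$I$ and the boundaries of the known branches. So on the event that $z_{n+1}$ lies
in a left bubble, its branch $K$ in $D_n$ has distribution $p\,\sH_{z_{n+1}}$,
restricted to roots on that arc. Given $K$, the curve has law $\SLE$ in
$D_n\setminus K$. The branch in $D$ is $K$ continued along the earlier branches,
exactly as in the algorithm. This completes the induction.

The law of the branches of $\eta$ does not involve an order. So
$\sW_{\mathbf z}$, restricted to roots in $I$, does not depend on the order
either. Now let $I$ increase to the circle with one point removed. This limit
also shows that in the algorithm every $z_i$ a.s.\ lies in a bead, so the
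$\Gamma_i$ are well defined.
\end{proof}

The next lemma says that, thanks to the coin, an extra starting point has no
effect on the others.

\begin{lemma}[Deletion]\label{delete}
Run the uncolored algorithm for a list $(z,\mathbf w)$, where
$\mathbf w=(w_1,\dots,w_k)$. Let $U$ be the union of the branches of the $w_i$,
and let $N'$ be the number of first beads contained in $U$. Then the law of the
branches of the $w_i$, weighted by $p^{N'}$, is $\sW_{\mathbf w}$.
\end{lemma}

\begin{proof}
If a hull is started from $w_i$, its first bead lies in $U$. The first bead of the
hull from $z$ lies in $U$ exactly when $z\in U$. So $N'=N-\one(z\notin U)$. For a
function $G\ge0$ of the branches of the $w_i$, Theorem \ref{exchange} gives
$$
\ev\big[p^{N'}G\big]
=\int p^{-\one(z\notin U)}\,G\ d\sW_{(z,\mathbf w)}
=\int p^{-\one(z\notin U)}\,G\ d\sW_{(\mathbf w,z)}.
$$
When $z$ is treated last, it starts a hull exactly when $z\notin U$. Its factor
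$p$ is thus cancelled, and the last integral equals $\int G\,d\sW_{\mathbf w}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A bead is black exactly when its branch is rooted in $I$ and no first bead on that
branch was repainted. Fix a finite set $L$ of indices. Let $N_L$ be the number of
first beads contained in $\bigcup_{i\in L}\Gamma_i$. The coins are independent of
the hulls, so for every function $G\ge0$ of $(\Gamma_i)_{i\in L}$,
\begin{equation}\label{black}
\ev\big[G;\ z_i\mbox{ is black for all }i\in L\big]
=\ev\big[p^{N_L}G;\ \Gamma_i\mbox{ is rooted in }I\mbox{ for all }i\in L\big].
\end{equation}

Only the first $n=\max L$ steps matter here. Let $j<n$ be the largest index not in
$L$, if there is one. We claim that deleting $z_j$ from the list does not change
the right side of (\ref{black}).

Condition on the first $j-1$ steps. If $z_j\notin D_{j-1}$, the claim is clear.
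Otherwise, let $\mathbf w$ list those of $z_{j+1},\dots,z_n$ that lie in
$D_{j-1}$. The branches of $\mathbf w$ in $D_{j-1}$ determine all the $\Gamma_i$
with $i\in L$. They also determine how many first beads from the first $j-1$ steps
lie on these. The remaining part of $N_L$ is the number $N'$ of Lemma
\ref{delete}. That lemma, applied in $D_{j-1}$, proves the claim.

Delete in this way all indices outside $L$. The right side of (\ref{black})
becomes the integral of $G$ against $\sW_{(z_i)_{i\in L}}$, restricted to roots in
$I$. By Theorem \ref{exchange}, this is the expectation of $G$ for the branches of
$\eta$, on the event that all $z_i$ with $i\in L$ lie in left bubbles.

Let $Y_i=\Gamma_i$ if $z_i$ is black, and $Y_i=\emptyset$ otherwise. Define $Y_i'$
in the same way from the left bubbles of $\eta$. We have shown that $(Y_i)$ and
$(Y'_i)$ give the same probability to all events
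$\bigcap_{i\in L}\{Y_i\in B_i\}$ with $\emptyset\notin B_i$. These events form a
generating $\pi$-system. So the two sequences have the same law, and we may couple
them to be equal. Every bead and every bubble is a nonempty open set, and thus
contains some $z_i$. Hence the black beads are the left bubbles, and they have the
same branches.

The jumps of $X$ are dense. So in every time interval $\eta$ traces a whole left
bubble and a whole right bubble. The order in which two left bubbles are closed is
their contour order in the planar forest formed by their branches. It follows that
the branches determine $\eta$ up to parametrization, as their contour.

Finally, white beads are open and disjoint from the left bubbles. They are
therefore disjoint from $\eta$, and lie on its right. They are dense there, since
they contain every $z_i$ on that side. Every point of $\eta$ is a limit of bubbles
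from both sides, and no other point is. This gives the statement about the range.
\end{proof}

\section{The value of the bias $p$}\label{s.value}

The following completes the proofs of Theorems \ref{main}--\ref{general}.

\begin{proposition}\label{value}
We have $p=1-4/\kappa$.
\end{proposition}

\begin{proof}
We compute the quantum area of the terminal disk under $\sZ$ in two ways, keeping
track of the boundary length $\ell$ of the zipped surface. By Fact \ref{disks}, the
length has density $k\ell^{-1-\alpha}$ under $\QD_1$ and $k\ell^{-2-\alpha}$ under
$\QD$, for some $k>0$.

First use $\sZ=\QD\otimes m$. Since $m(z\in\beta)=p$ for every $z$, the
$m$-integral of the area of $\beta$ is $p$ times the area of the disk. So under
$\sZ$ weighted by the area of $\beta$, the length has density
$$p\cdot A_0\ell^2\cdot k\ell^{-2-\alpha}=pA_0k\,\ell^{-\alpha}.$$

Next use the definition of $\sZ$ by zipping. The unzipped disk has length
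$\ell+|S|$, and given its length, $\beta$ has mean area $A_0|\beta|^2$. Comparing
the two densities, we get
\begin{equation}\label{area}
p\,\ell^{-\alpha}=\int\sS(dS)\,|\beta|^2\,(\ell+|S|)^{-1-\alpha}.
\end{equation}

Differentiating $\lambda^\alpha=\int(e^{-\lambda x}-1+\lambda x)\,\Pi(dx)$ once
and twice gives
$$
\int(1-e^{-\lambda x})\,x\,\Pi(dx)=\alpha\lambda^{\alpha-1},\qquad
\int e^{-\lambda x}x^2\,\Pi(dx)=\alpha(\alpha-1)\lambda^{\alpha-2}.
$$
Under $\sB_2$ the length has distribution $x\,\Pi(dx)$. Therefore
$$
\int\sS(dS)\,|\beta|^2e^{-\lambda|S|}
=\int_0^\infty e^{-h\alpha\lambda^{\alpha-1}}dh\cdot
\alpha(\alpha-1)\lambda^{\alpha-2}=\frac{\alpha-1}{\lambda}.
$$
So under $\sS$ weighted by $|\beta|^2$, the length $|S|$ is distributed as
$\alpha-1$ times Lebesgue measure. The right side of (\ref{area}) is then
$(\alpha-1)\ell^{-\alpha}/\alpha$. Hence $p=1-1/\alpha=1-4/\kappa$.
\end{proof}

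For $\kappa=6$ the constant can be read off from two Brownian motions.

\begin{corollary}\label{two}
Let $K$ be the Brownian hull from $z$, let $\beta$ be its first bead, and let
$w\ne z$. Let $t=\pr(w\in K\setminus\beta)$. Let $s$ be the probability that
$w\notin K$ and an independent Brownian motion from $w$ leaves $D\setminus K$
through $\partial\beta$. Then $s=3t$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{delete} to the list $(z,w)$. The number $N'$ equals $0$ with
probability $t$, equals $2$ with probability $s$, and equals $1$ otherwise. The
total mass of $\sW_{(w)}$ is $p$. So $t+p(1-t-s)+p^2s=p$, which gives $t=ps$.
\end{proof}

\begin{remark}[No other bias works]\label{bias}\rm
Let $\kappa=6$, paint the whole circle black, and keep first beads with
probability $q$. If $w$ is treated first, it is black with probability $q$. If it
is treated after $z$, the probability is
$$t+q(1-t-s)+q^2s=q+(1-q)(1/3-q)s.$$
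Since $s>0$, these agree only for $q=1/3$ and $q=1$. For $q=1$ everything is
black, but the law of the branches depends on the order. Indeed, consider the
event that $w\in\Gamma_z$ and $z\notin\Gamma_w$. It has probability $t>0$ when $z$
comes first. By Theorem \ref{exchange}, it has probability $3t$ when $w$ comes
first.
\end{remark}

\subsection*{Open questions and conjectures}

\begin{question}\rm
Corollary \ref{two} and the symmetry in Theorem \ref{exchange} involve only
Brownian motion, but our proof uses SLE and quantum gravity. Is there a direct
proof? One might lead to a derivation of the intersection exponents from beads,
which \cite{virag} asked for and which we do not provide.
\end{question}

\begin{conjecture}\rm
Run the algorithm with simple random walks on a fine square grid, treating the
vertices in an arbitrary order. Then the contour of the black forest converges to
$\SLE_6(-1;1)$ as the mesh tends to zero.
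\end{conjecture}

\begin{question}\rm
The algorithm makes sense in multiply connected domains. Is there a rule for beads
that surround a hole which makes the black forest independent of the order?
\end{question}

\end{document}
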